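\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ob}{\mathfrak{o}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\sph}{sph}
\title{Integral Splitting of Hamiltonian Fibrations}
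\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Fix a closed connected symplectic manifold $(M,\omega)$. A \emph{Hamiltonian fibration} is a fiber bundle $M\to P\to B$ with structure group $\Ham(M,\omega)$. Throughout, $\Lambda$ is a subring of $\Q$, and $MU_\Lambda$ is the corresponding localization of the complex bordism spectrum. Our goal is the following result.

\begin{theorem}[Integral splitting]\label{thm:main}
Let $P\to B$ be a Hamiltonian fibration over a connected CW complex such that $H_i(B;\Lambda)$ is a free $\Lambda$-module for all $i\geq2$. Then the unit map $\Sigma^\infty_+M\to MU_\Lambda\wedge M_+$ extends over $\Sigma^\infty_+P$. Consequently, for every complex-oriented cohomology theory $\mathbb E$ whose coefficient ring is a $\Lambda$-algebra, the restriction $\mathbb E^*(P)\to\mathbb E^*(M)$ is split surjective, and
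\[
\mathbb E^*(P)\cong\mathbb E^*(B\times M).
\]
\end{theorem}

Thus $H^*(P;\Z)\cong H^*(B;\Z)\otimes H^*(M;\Z)$ over every finite complex with torsion-free homology. Over an arbitrary finite complex, splitting can fail only at the torsion primes of the \emph{base}. Nothing is assumed about the fiber, whose homology may have any torsion. Even for algebraic families this goes beyond Hodge theory, since the degeneration theorem of Blanchard and Deligne \cite{Bl,De} concerns characteristic zero.

\begin{theorem}\label{thm:proj}
Let $P\to B$ be a smooth projective morphism with connected fibers, where $B$ is a simply connected smooth quasi-projective complex variety. If $H_*(B;\Z)$ has no $p$-torsion, then the Leray spectral sequence with $\F_p$ coefficients degenerates at $E_2$. If $H_*(B;\Z)$ is torsion-free, the same holds with $\Z$ coefficients.
\end{theorem}

Rational splitting over $S^2$ is due to Lalonde, McDuff and Polterovich \cite{LMP,McD}. Lalonde and McDuff \cite{LM} treated further bases and asked whether it holds over every base; this is the case $\Lambda=\Q$ of Theorem \ref{thm:main}. Our concern is with the finite primes. There the first general result is the case $B=S^2$, proved by Abouzaid, McLean and Smith \cite{AMS} and reproved for ordinary cohomology in \cite{BX1}. The global Kuranishi charts of \cite{AMS} then led to Hamiltonian Floer theory over $\Z$ and to integral forms of the Arnol'd conjecture \cite{Rez,BX2}. The splitting theorem itself was extended to products of Grassmannians by Bai and Pomerleano \cite{BP}. With field coefficients, Bai, Pomerleano and Xu \cite{BPX} extended it to stably rational bases, where torsion is allowed, and to certain other rationally connected bases. In these results the base is covered by holomorphic spheres. Theorem \ref{thm:main} asks for no geometry on $B$. It applies equally to tori, to K3 surfaces and to hypersurfaces of general type.

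The proof trivializes the fiberwise complex cobordism of $P$ one cell of $B$ at a time. It has a symplectic half and a topological half. In Section \ref{sec:charts} we use global charts to show that, in Morava $E$-theory, $P$ becomes trivial over any family of nodal spheres mapping continuously to the base through a fixed point. The attaching map of a $k$-cell is a family of spheres parametrized by $S^{k-3}$, and the obstruction on that cell vanishes if this family bounds in the space of nodal spheres. In Section \ref{sec:operad} we show that it does bound after $K(n)$-localization. We approximate the space of nodal spheres by an algebra over the Deligne--Mumford operad with one cell for each cell of the base. Its attaching classes are torsion, because $\dim_{\mathbb R}\cM_{0,m+1}<2m-3$. On the other hand, $K(n)$-local free algebras over this operad have no torsion. Inductively, the localized algebra is free.

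Several ideas are borrowed. Counting holomorphic sections goes back to Seidel \cite{Sei}, and Lalonde and McDuff \cite{LM} applied it to the spheres through a point of the base. Detecting statements about $MU$ by Morava theories follows \cite{AMS}. We were guided by the multiplicative map from $\Omega\Ham(M,\omega)$ to quantum cohomology \cite{Sav,Tel}, and by the relation between little discs and Deligne--Mumford spaces \cite{DC}. Lemma \ref{lem:rational} is a form of the unobstructedness phenomenon familiar from \cite{BK}. The main new ingredient is Proposition \ref{prop:bound}.

\begin{remark}
A hypothesis on torsion is needed at every prime. The generator of $\pi_1PU(p)$ defines a $\CP^{p-1}$-bundle over $S^2\cup_pD^3$ in which the hyperplane class transgresses to a generator of $H^3(S^2\cup_pD^3;\F_p)$. Nor is it enough to constrain $H_2$: the flag bundle $BT\to BG_2$ has a $3$-connected base and does not split modulo $2$ \cite{Bo}.
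\end{remark}

\section{Basic Notions}
\subsection{Homotopy-theoretic conventions}
Limits, colimits and algebra structures are understood in the homotopy-coherent sense \cite{HA}. We write $R^Y$ for the spectrum of maps from $Y_+$ to $R$.

\paragraph{Morava $E$-theory.}
For a prime $p$ and a height $n\geq1$, let $E$ be Morava $E$-theory, with
\[
E_*=W(\F_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}].
\]
It is a $K(n)$-local, complex-oriented $E_\infty$-ring. It is Landweber exact for a map $BP_*\to E_*$ sending $v_i$ to a unit multiple of $u_i$ for $i<n$. For an $E$-module $N$, let $N/I_j$ be the iterated cofiber $N/(p^j,u_1^j,\dots,u_{n-1}^j)$. Then \cite{HSt}
\begin{equation}\label{eq:completion}
L_{K(n)}N\simeq\lim_jN/I_j,\qquad (L_{K(n)}N)/I_j\simeq N/I_j .
\end{equation}
We call $N$ \emph{free} if it is a sum of shifts of $E$. In that case $\pi_*L_{K(n)}N$ is the completion of a free $E_*$-module, so it is torsion-free.

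\begin{lemma}\label{lem:detect}
Let $F$ be a finite spectrum. A class $x\in MU_*(F)$ whose image in $\pi_*(E/I_j\wedge MU\wedge F)$ vanishes for all $p,n,j$ is zero.
\end{lemma}
\begin{proof}
Suppose $x\neq0$, and choose $p$ with $x\neq0$ in $MU_*(F)_{(p)}$. The unit $MU_{(p)}\to BP\wedge MU$ has a retraction. Hence the image of $x$ in $(BP\wedge MU)_*(F)=BP_*(F)[b_1,b_2,\dots]$ has a nonzero coefficient $y\in BP_*(F)$. It suffices to detect $y$ in some $(E/I_j)_*(F)$.

The module $BP_*(F)$ is finitely presented. So for some $m$ it has the form $BP_*\otimes_RN$, where $R=\Z_{(p)}[v_1,\dots,v_m]$ and $N$ is a graded $R$-module containing $y$. For $n>m$ we have $E_*(F)=E_*\otimes_RN$. The map $R\to E_*$ is flat and sends the annihilator of $y$ into $(p,u_1,\dots,u_{n-1})$. Hence $y\neq0$ in $E_*(F)$. Finally $E_*(F)=\lim_j(E/I_j)_*(F)$ by \eqref{eq:completion}, as the groups in this tower are finite in each degree.
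\end{proof}

\paragraph{Local systems.}
Let $P\to X$ be a Hamiltonian fibration and $R$ an $E_\infty$-ring. The $R$-modules $R^{P_x}$ form a local system $\cH_R$ on $X$. A \emph{trivialization} is an equivalence to $\cH_R$ from the constant local system $R^M$. The endomorphism ring spectrum of $R^M$ is $\cE_R=R\wedge F$, where $F$ is the smash product of $\Sigma^\infty_+M$ with its dual. Two trivializations over $Y$ differ by a unit of the ring $\cE_R^0(Y)$.

Suppose $X=X'\cup D^k$ with $k\geq2$, and let $t$ be a trivialization over $X'$. Let $t_D$ be the trivialization over $D^k$ which agrees with $t$ at the base point. Over $S^{k-1}$ we can write
\begin{equation}\label{eq:obstruction}
t^{-1}t_D=1+\ob\cdot\iota,\qquad \ob\in\pi_{k-1}\cE_R,
\end{equation}
where $\iota$ is the generator of the reduced stable cohomotopy of $S^{k-1}$. The trivialization $t$ extends over $X$ if and only if the \emph{obstruction} $\ob$ vanishes.

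\begin{definition}
A CW complex is \emph{minimal} if it has one $0$-cell $x_0$, no $1$-cells, based attaching maps and zero cellular differential, and if its $3$-skeleton is a wedge of spheres.
\end{definition}
By the Hurewicz theorem, the last condition follows from the others up to homotopy equivalence.

\subsection{Families of nodal spheres}
As in \cite{AMS,Rez}, we rigidify nodal curves by mapping them to projective space. For $d\geq1$, let $\cF(\ell,d)\subset\cM_{0,1}(\CP^\ell,d)$ be the open set of stable maps whose image spans a $d$-plane. Such a map is given by a complete linear system and has no automorphisms. Hence $\cF(\ell,d)$ and its universal curve $\cC(\ell,d)$ are smooth quasi-projective varieties, and smooth curves are dense in $\cF(\ell,d)$ \cite{FP}. We call the marked point $\infty$.

\begin{definition}
Let $(X,x_0)$ be a finite CW complex and $T$ a finite connected simplicial complex. A \emph{family of spheres in $X$} over $T$ consists of a map $T\to\cF(\ell,d)$, and a continuous map $f$ from the pullback of $\cC(\ell,d)$ to $X$ which sends the section $\infty$ to $x_0$.
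\end{definition}

Let $\Sph(X)$ be the space of pairs $(b,f)$, where $b\in\cF(\ell,d)$ sends $\infty$ to $[1:0:\dots:0]$, and $f$ is a based map from the curve over $b$ to $X$. For fixed $\ell$ we use the Hausdorff topology on graphs, and we then take the union over $\ell$. The projection $\cC(\ell,d)\to\cF(\ell,d)$ is proper and open. So a map $T\to\Sph(X)$ is the same thing as a family of spheres with this normalization at $\infty$.

\paragraph{Thickenings.}
Given a family over $T$, embed $T$ in some $\C^b$, and thus in $\cF(\ell,d)\times\C^b$ as a graph. Let $\pi:\cC(\ell,d)\times\C^b\to\cF(\ell,d)\times\C^b$ be the projection. Since $X$ is an absolute neighborhood retract and $\pi$ is proper, there is a connected open set $U\supset T$ such that $f$ extends to $\Sigma=\pi^{-1}(U)$, still sending the section $\infty$ to $x_0$. We call $(U,\Sigma,f)$ a \emph{thickening}. Here $\pi:\Sigma\to U$ is a proper holomorphic map of connected K\"ahler manifolds. Its fibers are homologous, and their common image in $H_2(X;\Z)$ is the \emph{class} of the family.

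\subsection{Algebras over operads}\label{sec:operad-conventions}
A topological symmetric sequence $\mathcal P$ acts on spectra by
\[
\mathcal P(V)=\bigoplus_m\bigl(\mathcal P(m)_+\wedge V^{\wedge m}\bigr)_{h\Sigma_m}.
\]
If $\mathcal P$ is an operad, this is the free $\mathcal P$-algebra on $V$. To \emph{attach a cell} to an algebra $A$ along $w\in\pi_iA$ is to form the pushout of algebras $A\leftarrow\mathcal P(S^i)\to\mathcal P(*)$. If $A$ is free and $w=0$, the result is free. The same definitions apply to rational spectra and to $K(n)$-local $E$-modules. The functors $\Q\otimes-$ and $L_{K(n)}(E\wedge-)$ preserve free algebras and cell attachments.

Let $\cD$ be the operad of disjoint little $2$-discs, \emph{without} a nullary operation. By an $E_2$-ring we mean a unital one. We use three standard facts.
\begin{enumerate}
\item[(E1)] The forgetful functor from $E_2$-rings to $\cD$-algebras has the left adjoint $A\mapsto\mathbb S\oplus A$. It identifies $E_2$-rings with those $\cD$-algebras whose homotopy ring has a unit, and the maps preserving that unit \cite[\S5.4.4]{HA}.
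\item[(E2)] For an $E_2$-ring $A$ and $a\in\pi_0A$, there is a universal $E_2$-ring $A[a^{-1}]$ under $A$ in which $a$ is invertible. Its homotopy is $(\pi_*A)[a^{-1}]$. If $A$ is free on $a_1,\dots,a_r\in\pi_0$ and $a=a_1\cdots a_r$, then $A[a^{-1}]\simeq\Sigma^\infty_+\Omega^2(\bigvee_rS^2)$ by the group completion theorem \cite{Seg,MSeg}.
\item[(E3)] The double delooping of $E_2$-spaces preserves colimits. It sends the free $E_2$-space on a pointed space $K$ to $\Sigma^2K$, and is inverse to $\Omega^2$ on grouplike $E_2$-spaces \cite[\S5.2.6]{HA}.
\end{enumerate}

\section{Global Kuranishi charts for families of spheres}\label{sec:charts}
In this section $X$ is a finite simply connected CW complex, and $P\to X$ is a Hamiltonian fibration.

\subsection{The virtual class}
Our only analytic input, apart from Gromov compactness, is the virtual class of Abouzaid, McLean and Smith.

\begin{theorem}[\cite{AMS,AMS2}]\label{thm:vfc}
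Let $W$ be a closed symplectic manifold with a tame almost complex structure. Let $\cM$ be the space of two-pointed genus zero stable maps in a fixed homology class, and $v$ its virtual dimension. Every map $\phi$ from $\cM$ to a finite CW complex $Y$ determines a class $\phi_*[\cM]\in E_v(Y)$, which is homotopy invariant and natural in $Y$. If $O$ is a compact codimension zero submanifold of the locus of regular embedded spheres, then the collapse $\cM\to O/\partial O$ sends $[\cM]$ to a fundamental class of $(O,\partial O)$.
\end{theorem}

We recall how the construction yields this formulation. One has $\cM=s^{-1}(0)/G$ for a smooth, stably complex global Kuranishi chart $(G,\mathcal T,\mathcal V,s)$ \cite[\S6]{AMS}; see \cite{HSw,AB} for accounts with tame almost complex structures. Shrink $\mathcal T$ so that $\phi$ extends to $\mathcal T/G$. The section $s$ pulls the Thom class of $\mathcal V$ back to a compactly supported Borel-equivariant class. Cheng's Poincar\'e duality for orbifolds \cite[\S2.1]{AMS2} converts it to a class in $\pi_vL_{K(n)}(E\wedge\mathcal T_{hG+})$. One pushes this forward to $E\wedge Y_+$, which is $K(n)$-local. Near a regular embedded sphere, $G$ acts freely and $s$ is topologically transverse, so there the construction is ordinary Poincar\'e duality.

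\subsection{Closing up a symplectic manifold}
Our targets will be open manifolds. The next lemma lets us apply Theorem \ref{thm:vfc} to them as it stands.

\begin{lemma}\label{lem:close}
Let $(Q,\Omega)$ be a compact symplectic manifold with boundary, with $[\Omega]$ integral. Then the product of the interior of $Q$ with a small ball in some $\C^c$ is symplectomorphic to an open subset of a closed symplectic manifold.
\end{lemma}
\begin{proof}
Let $g:Q\to Gr$ classify the complex vector bundle $TQ$, so that $TQ\cong g^*\xi$ for the tautological bundle $\xi$. Give the Grassmannian an integral K\"ahler form $\omega_{Gr}$. Every closed integral $2$-form is pulled back from a Fubini--Study form \cite{NR}, so $\Omega-g^*\omega_{Gr}=h^*\omega_{FS}$ for some $h:Q\to\CP^N$. Choose an embedding $e:Q\to\mathbb{RP}^{N'}\subset\CP^{N'}$. Then $i=(g,h,e)$ is a symplectic embedding into $Y=Gr\times\CP^N\times\CP^{N'}$. Let $\nu$ be its normal bundle.

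Choose a complex vector bundle $\zeta$ on $Y$ such that $TY\oplus\zeta$ is stably isomorphic to $\xi$. Then $\nu\oplus i^*\zeta$ is stably trivial, and it is trivial after adding trivial summands to $\zeta$. Minimal coupling gives $W=\mathbb P(\zeta\oplus\C)$ a symplectic form for which $Y$, with its given form, is a symplectic submanifold with normal bundle $\zeta$. Thus $Q\subset W$ has trivial normal bundle, and the symplectic neighborhood theorem applies.
\end{proof}

\subsection{Trivialization over a family of spheres}

\begin{proposition}\label{prop:trivial}
Every family of spheres in $X$ has a thickening $(U,\Sigma,f)$ such that $f^*\cH_E$ is trivial.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to class zero.}
Take any thickening, and a compact connected triangulated neighborhood $T_1\subset U$ of $T$. To each curve over $T_1$, glue at $\infty$ the line in $\CP^{\ell+1}$ joining the image of $\infty$ to $[0:\dots:0:1]$, and mark the latter point instead. Extend $f$ over these lines by one fixed map $S^2\to X$ which sends both poles to $x_0$ and represents minus the class of the family.

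This requires the added lines to form a trivial bundle. To arrange that, first note that they are the fibers of $\mathbb P(L\oplus\C)$, where $L$ is the pullback of $\cO_{\CP^\ell}(-1)$ by evaluation at $\infty$. Choose a bundle injection $\C^{\ell+1}\otimes L^{-1}\to\C^{\ell'+1}$ over $T_1$ which sends $L\otimes L^{-1}=\C$ to the first axis. Composing with it replaces the maps to $\CP^\ell$ by maps to $\CP^{\ell'}$ which send $\infty$ to a fixed point. This changes neither the curves nor $f$.

We obtain a family of class zero over $T_1$. A trivialization on a thickening of it pulls back to a trivialization on $\pi^{-1}(\operatorname{int}T_1)$. So we may assume that the class is zero.

\emph{Step 2: the target.}
Take a thickening, and give $Q=f^*P\to\Sigma$ the structure of a smooth Hamiltonian fibration. Choose a small ball $U_0\subset U$ over which $\Sigma$ is biholomorphic to $U_0\times\CP^1$, with the marked point at $\infty$. Since $X$ is simply connected and the class is zero, $f$ is null-homotopic on $U_0\times\CP^1$. Hence $Q$ is trivial there.

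After shrinking $U_0$, choose a Hamiltonian connection and fiberwise compatible almost complex structures which are respectively trivial and constant over $U_0\times\CP^1$. Let $\tau$ be the coupling form. Let $J$ be the almost complex structure which agrees with the chosen ones on the fibers, and with that of $\Sigma$ on the horizontal spaces. Over any compact part of $\Sigma$, the sum of $\tau$ and a large multiple of the K\"ahler form tames $J$. After a small perturbation and a rescaling, this form is integral.

Now shrink $U$, keeping it connected and keeping $T\cup U_0$ inside it, and apply Lemma \ref{lem:close}. For a small ball $\mathbb B\subset\C^c$, the manifold $Q^+=Q\times\mathbb B$ becomes an open subset of a closed symplectic manifold $W$, and $J\times i$ extends to a tame almost complex structure on $W$. Put $V=U\times\mathbb B$ and $V_0=U_0\times\mathbb B$. The projections $Q^+\to\Sigma\times\mathbb B\to V$ are proper and holomorphic.

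\emph{Step 3: the moduli space.}
Let $A\in H_2(Q^+;\Z)$ be the class of the middle factor of $V_0\times\CP^1\times M$. Let $\cM$ be the space of two-pointed genus zero stable maps to $W$ in the image of this class. The maps which lie in $Q^+$ and represent $A$ there form an open subset $\mathcal U\subset\cM$. Such a map projects to a null-homologous holomorphic curve in the K\"ahler manifold $V$, hence to a point. By Gromov compactness, $ev_2:\mathcal U\to Q^+$ is therefore proper.

Consider an element of $\mathcal U$ lying over $V_0$. Pairing $A$ with the K\"ahler form of $\Sigma$ shows that it has degree one over $\CP^1$. Pairing $A$ with $\tau$ shows that its projection to $M$ has zero area, and so is constant. Hence the part of $\mathcal U$ over $V_0$ is $V_0\times\CP^1\times\CP^1\times M$, where the two middle factors record the marked points. Off their diagonal, it consists of embedded spheres whose linearized operator is the standard $\bar\partial$ on the sum of $T\CP^1$ and a trivial bundle. These spheres are regular. In particular $v=\dim Q^++2$.

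\emph{Step 4: the correspondence.}
As $f(\infty)=x_0$, the bundle $Q^+$ is trivial over a tubular neighborhood of the section $\infty$ of $\Sigma\times\mathbb B\to V$. The normal bundle of this section is pulled back from the hyperplane bundle on some $\CP^{l-1}$. Collapsing the complement of the tube gives a map
\[
c:Q^+\to\CP^l\wedge M_+ .
\]
After shrinking $V_0$, we may assume that over $V_0$ the tube is $V_0\times\Delta$ for a disc $\Delta$ about $\infty$. Since $\Ham(M,\omega)$ is connected, we may also assume that its trivialization there is the one from Step 2.

Let $B_0$ be a small closed ball in $V_0\times(\CP^1\setminus\Delta)$. Choose a compact connected codimension zero submanifold $\overline\Sigma\subset\Sigma\times\mathbb B$ whose interior contains $B_0$ and $\pi^{-1}(T)\times0$. Let $\overline Q$ be its preimage, and $q:Q^+\to\overline Q/\partial\overline Q$ the collapse. By properness, $(q\circ ev_2)\wedge(c\circ ev_1)$ takes the base point as its value outside a compact subset of $\mathcal U$. It therefore extends to
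\[
\phi:\cM\to(\overline Q/\partial\overline Q)\wedge\CP^l\wedge M_+ .
\]
Pairing $\phi_*[\cM]$ with the complex orientation in $\widetilde E^2(\CP^l)$ gives a class in $\widetilde E_{\dim Q^+}\bigl((\overline Q/\partial\overline Q)\wedge M_+\bigr)$. By Poincar\'e duality on the almost complex manifold $\overline Q$, this is a map of $E$-modules $E^M\to E^{\overline Q}$. Equivalently, it is a map $\Psi$ from the constant local system $E^M$ on $\overline\Sigma$ to $f^*\cH_E$.

Restriction to the fiber over the center of $B_0$ is dual to the collapse $\overline Q/\partial\overline Q\to(B_0/\partial B_0)\wedge M_+$. By Step 3, the composite of $\phi$ with this collapse factors through $O/\partial O$, where $O=B_0\times\Delta\times M$ consists of regular embedded spheres. On $O/\partial O$ it is the smash product of the identity of $B_0/\partial B_0$, the bottom cell $\Delta/\partial\Delta\to\CP^l$, and the diagonal of $M$. By Theorem \ref{thm:vfc}, the stalk of $\Psi$ at this point is thus the correspondence defined by a fundamental class of the diagonal. It is multiplication by a unit of $E^0(M)$.

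Since $\overline\Sigma$ is connected, $\Psi$ is an equivalence everywhere. To finish, shrink $U$ so that $\Sigma\times0\subset\overline\Sigma$.
\end{proof}

\section{Nodal spheres and the Deligne--Mumford operad}\label{sec:operad}
This section is purely topological. Let $\cO$ be the operad with $\cO(1)$ a point and $\cO(m)=\cM_{0,m+1}$ for $m\geq2$. The marked points are $\infty,p_1,\dots,p_m$, and composition is gluing.

\subsection{Little discs on nodal curves}
Each component of a genus zero nodal curve with a marked point $\infty$ has one special point which is nearest to $\infty$. The complement of that point in the component is an affine line.

\begin{definition}
For $m\geq1$, let $\cN(m)\subset\cM_{0,2m+1}$ be the set of stable curves with marked points $\infty,p_1,q_1,\dots,p_m,q_m$ such that:
\begin{itemize}
\item $p_i$ and $q_i$ lie on the same component, for each $i$;
\item the affine embeddings of the closed unit disc with $0\mapsto p_i$ and $1\mapsto q_i$ have pairwise disjoint images, which contain no nodes.
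\end{itemize}
\end{definition}

The operad $\cD$ acts on $\cN$ from the right by inserting little discs. This leaves the underlying curve unchanged. The operad $\cO$ acts from the left by gluing at $\infty$, and the two actions commute. Acting on the point $\cN(1)$ gives a map of left $\cO$-modules $\cO\to\cN$.

\begin{lemma}\label{lem:retract}
Each map $\cO(m)\to\cN(m)$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
Let $m\geq2$, and forget the points $q_i$. The components which get contracted are those whose only special points are $p_i$, $q_i$ and one node. Record the tangent vector $q_i-p_i$ at $p_i$, taking it to be zero if the component is contracted. This identifies $\cN(m)$ with a fiberwise star-shaped open subset of the vector bundle $\bigoplus_iT_{p_i}$ over $\cM_{0,m+1}$. The map in the statement is the zero section.
\end{proof}

For a $\cD$-algebra $A$ in spectra, define an $\cO$-algebra by the bar construction
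\[
\cZ(A)=\bigl|\,\cN\cD^{\bullet}(A)\,\bigr| ,
\]
and let $\eta:A\to\cZ(A)$ be the map given by $\cN(1)$.

\begin{lemma}\label{lem:envelope}
The functor $\cZ$ preserves free algebras and cell attachments. It has a right adjoint $\cG$, with unit $\eta$, which changes neither the underlying spectrum nor the product on homotopy groups.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:retract}, $\cZ(\cD(V))\simeq\cN(V)\simeq\cO(V)$ naturally in $V$. Hence $\cZ$ preserves coproducts of free algebras. It preserves sifted colimits by construction, and every algebra is a geometric realization of free ones. So $\cZ$ preserves all colimits and has a right adjoint. Passing to right adjoints in $\cZ\circ\cD\simeq\cO$ shows that $\cG$ preserves underlying spectra. The two products agree because $\cN(2)$ is connected.
\end{proof}

Let $X$ be a finite minimal complex with $2$-cells $a_1,\dots,a_r$, where $r\geq1$. These form a basis of $\pi_2X$. The \emph{weight} is the homomorphism $\pi_2X\to\Z$ sending each $a_i$ to $1$. The components of positive weight form a $\cD$-algebra $\Omega^2_{>0}X\subset\Omega^2X$. Define
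\[
\sph:\Omega^2_{>0}X\to\Sph(X)
\]
by sending an element $y$ of weight $d$ to a fixed parametrized rational normal curve of degree $d$, with the map to $X$ which is $y$ on the unit disc and constant outside it.

\begin{lemma}\label{lem:realize}
The map $\Sigma^\infty_+\sph$ factors through $\eta:\Sigma^\infty_+\Omega^2_{>0}X\to\cZ(\Sigma^\infty_+\Omega^2_{>0}X)$.
\end{lemma}
\begin{proof}
The target of $\eta$ is the suspension spectrum of the same bar construction formed in spaces. A point of $\cN(m)\times(\cD^q\Omega^2_{>0}X)^m$ determines a curve $C$ with $m$ discs and, by composition, an element of $\Omega^2_{>0}X$ for each disc. Let $d_1,\dots,d_m$ be their weights, and $d=\sum d_i$. These elements define a map $f:C\to X$ which is constant off the discs. Let $L$ be the line bundle on $C$ of the divisor $\sum d_ip_i$. It is globally generated, with $h^0(L)=d+1$ and $h^1(L)=0$.

Add to the data a holomorphic map $b:C\to\CP^\infty$ which has the same degree as $L$ on each component, spans a $d$-plane, and sends $\infty$ to $[1:0:\cdots]$. Such maps correspond to linear injections $H^0(C,L)^*\to\C^\infty$ taking evaluation at $\infty$ to the first basis vector. They therefore form a bundle with contractible fibers. The map $b$ is stable, because a component with no disc has at least three special points. As $b$ has no automorphisms, $\Sigma_m$ acts freely on the enlarged data, and its orbits compute the homotopy orbits.

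The face and degeneracy maps preserve $C$, $f$ and the degrees of the components. So the enlarged data form a simplicial space which is levelwise equivalent to the bar construction, and $(b,f)$ defines an augmentation from it to $\Sph(X)$. On the term $m=1$, $q=0$, this augmentation is $\sph$ up to homotopy.
\end{proof}

\subsection{Free algebras in Morava $E$-theory}

\begin{lemma}\label{lem:free}
If $V$ is a finite free $E$-module, then the free $K(n)$-local $\cO$-algebra on $V$ has torsion-free homotopy groups.
\end{lemma}
\begin{proof}
It suffices to show that each $L_{K(n)}(\cO(m)_+\wedge V^{\otimes m})_{h\Sigma_m}$ is a finite free $E$-module.

For $I\subsetneq\{1,\dots,m\}$ with $|I|\geq2$, let $L_I$ be the line bundle of the boundary divisor of $\cM_{0,m+1}$ on which the points indexed by $I$ come together. For $I=\{1,\dots,m\}$, let $L_I$ be the tangent line at $\infty$. A collection $\mathcal S$ of such subsets is \emph{nested} if any two members are disjoint or comparable. Together with the singletons it then forms a forest. Yuzvinsky's basis \cite{Yu,FY} of $H^*(\cM_{0,m+1};\Z)$ consists of the monomials
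\[
\mu=\prod_{I\in\mathcal S}c_1(L_I)^{e_I},\qquad \mathcal S\text{ nested},\quad 1\leq e_I\leq\#\{\text{children of }I\}-2 .
\]
The group $\Sigma_m$ permutes this basis. Write $G_\mu$ for the stabilizer of $\mu$, and $|\mu|$ for its degree.

The bundle $\bigoplus_IL_I^{\oplus e_I}$ is $G_\mu$-equivariant. Its Borel-equivariant Euler class is a $G_\mu$-map $\Sigma^{-|\mu|}E\to E^{\cO(m)}$, with the trivial action on the source. Induce these maps up to $\Sigma_m$ and sum over the orbits. The result is an equivalence, by the Atiyah--Hirzebruch spectral sequence. Dualizing, we get
\[
(\cO(m)_+\wedge V^{\otimes m})_{h\Sigma_m}\simeq\bigoplus_{\text{orbits of }\mu}\Sigma^{|\mu|}(V^{\otimes m})_{hG_\mu}.
\]
Now $G_\mu$ is the automorphism group of a forest with $m$ leaves whose inner vertices are labelled by the $e_I$. It is built by taking products and wreath products with symmetric groups. Accordingly, $(V^{\otimes m})_{hG_\mu}$ is built from $V$ by tensor products and extended powers $N\mapsto(N^{\otimes j})_{h\Sigma_j}$. By \cite[\S3]{Rk}, the $K(n)$-local extended powers of a finite free $E$-module are finite free.
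\end{proof}

\subsection{Free algebras over the rationals}
Forgetting marked points extends $\cO$ to an operad $\cO^+$ with $\cO^+(0)$ a point. Let $V$ be a finite-dimensional graded $\Q$-vector space in degrees $\geq0$. The free algebra
\[
\cO^+(V)=\bigoplus_{m\geq0}\bigl(C_*(\cO^+(m);\Q)\otimes V^{\otimes m}\bigr)_{\Sigma_m}=\Q\oplus\cO(V)
\]
has the quotient $\cO^+_{\leq s}(V)$ by the ideal of terms with $m>s$. Let $\mathfrak m$ be the augmentation ideal in the homology of this quotient.

By (E1), $\cG(\cO^+_{\leq s}(V))$ is an $E_2$-ring. The components $1+\mathfrak m_0$ of its underlying multiplicative space form a grouplike $E_2$-space. Let $Y_s(V)$ be its double delooping. This is a simply connected rational space of finite type, and naturally
\begin{equation}\label{eq:homotopy}
\pi_{i+2}Y_s(V)\cong\mathfrak m_i ,
\end{equation}
where for $i=0$ the isomorphism is the logarithm.

\begin{lemma}\label{lem:rational}
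The Hurewicz homomorphism of $Y_s(V)$ is injective.
\end{lemma}
\begin{proof}
We show that the differential of the minimal Sullivan model is zero. Fix $s$. Suppose inductively that, for every $V$, the differential has no terms of word length less than $m$, where $m\geq2$. Its part of word length $m$ then commutes with the linear parts of maps between these models. Dually, it is a multilinear operation
\[
\lambda:\pi_{k_1}\times\dots\times\pi_{k_m}\to\pi_{k_1+\dots+k_m-1},
\]
natural for maps between the spaces $Y_s(V)$. Under \eqref{eq:homotopy}, $\lambda$ becomes a natural $m$-linear operation on $\mathfrak m$ which raises the total degree by $2m-3$.

Any $m$ homogeneous elements of $\mathfrak m$ are the images of the generators under an algebra map from $\cO^+_{\leq s}(V')$, where $V'$ has a basis $x_1,\dots,x_m$. So it suffices to compute $\lambda(x_1,\dots,x_m)$. By naturality under rescaling each $x_i$, this element is linear in each generator. It therefore lies in $H_{2m-3}(\cM_{0,m+1};\Q)\otimes x_1\cdots x_m$. That group is zero, because $\cM_{0,m+1}$ has real dimension $2m-4$.
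\end{proof}

\subsection{Attaching maps bound}
Write $a=a_1\cdots a_r\in\Omega^2_{>0}X$. For a based map $\alpha:S^{k-1}\to X$, let $\hat\alpha:S^{k-3}\to\Omega^2X$ be its adjoint.

\begin{proposition}\label{prop:bound}
Let $X$ be a finite minimal complex with at least one $2$-cell. Let $\alpha:S^{k-1}\to X$, with $k\geq3$, be zero on reduced homology. Then for some $e\geq1$, the map
\[
\sph\circ(a^e\hat\alpha):S^{k-3}\to\Sph(X)
\]
sends the reduced fundamental class to zero in $(E/I_j)_{k-3}(\Sph(X))$, for all $p,n,j$.
\end{proposition}
\begin{proof}
Filter $X$ by $\bigvee_rS^2=X_0\subset\dots\subset X_l=X$, where $X_{i+1}=X_i\cup_{\alpha_i}D^{k_i}$, and put $\alpha_l=\alpha$ and $k_l=k$. Each $\alpha_i$ is zero on reduced homology. Let $w_i\in\pi_{k_i-3}\Sigma^\infty_+\Omega^2X_i$ be the reduced class of $\hat\alpha_i$. If $k_i=3$, then $w_i=0$.

For $i<l$, attaching a cell to the $E_2$-space $\Omega^2X_i$ along $\hat\alpha_i$ does not change $\pi_0$. The result is thus grouplike, and by (E3) it is $\Omega^2X_{i+1}$. Hence $\Sigma^\infty_+\Omega^2X_{i+1}$ is obtained from the $E_2$-ring $\Sigma^\infty_+\Omega^2X_i$ by attaching a cell along $w_i$.

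\emph{Step 1: a cellular model of positive weight.}
We construct $\cD$-algebras $A_i$, with maps $A_i\to\Sigma^\infty_+\Omega^2_{>0}X_i$ inducing equivalences
\begin{equation}\label{eq:model}
(\mathbb S\oplus A_i)[a^{-1}]\simeq\Sigma^\infty_+\Omega^2X_i .
\end{equation}
Let $A_0$ be free on $a_1,\dots,a_r$. Then \eqref{eq:model} holds by (E2). Given $A_i$, by \eqref{eq:model} there are $e_i\geq1$ and $\tilde w_i\in\pi_*A_i$ mapping to $a^{e_i}w_i$. We take $\tilde w_i=0$ if $k_i=3$.

For $i<l$, let $A_{i+1}$ be the result of attaching a cell to $A_i$ along $\tilde w_i$. The new cell of $X_{i+1}$ gives a null-homotopy of $w_i$. Multiplied by $a^{e_i}$, it lies in the summand of positive weight, and it defines a map $A_{i+1}\to\Sigma^\infty_+\Omega^2_{>0}X_{i+1}$. In any $E_2$-ring in which $a$ is invertible, multiplication by $a^{e_i}$ identifies the null-homotopies of $w_i$ with those of $a^{e_i}w_i$. So the two sides of \eqref{eq:model} for $i+1$ have the same universal property.

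Put $Z_i=\cZ(A_i)$ and $z_i=\eta(\tilde w_i)\in\pi_*Z_i$. By Lemma \ref{lem:envelope}, $Z_0$ is the free $\cO$-algebra on $a_1,\dots,a_r$, and $Z_{i+1}$ is obtained from $Z_i$ by attaching a cell along $z_i$.

\emph{Step 2: each $z_i$ is torsion.}
Assume this for all smaller indices. Then $\Q\otimes Z_i\simeq\cO(V)$, where $V$ is finite-dimensional, lies in degrees $\geq0$, and has a basis containing $a_1,\dots,a_r$. Let $\theta$ be the automorphism of $\cO^+(V)$ which adds $1$ to each of $a_1,\dots,a_r$ and fixes the other basis elements. The algebra maps
\[
\theta_s:\cO(V)\subset\cO^+(V)\xrightarrow{\ \theta\ }\cO^+(V)\to\cO^+_{\leq s}(V),\qquad s\geq1,
\]
are jointly injective on homology. So it is enough to show that $\theta_s(z_i)=0$, and we may assume $k_i\geq4$.

By adjunction and (E1), $\theta_s$ gives a map of $E_2$-rings $\mathbb S\oplus A_i\to\cG(\cO^+_{\leq s}(V))$. It sends $a_1,\dots,a_r$ into $1+\mathfrak m_0$, so by \eqref{eq:model} it extends over $\Sigma^\infty_+\Omega^2X_i$. Delooping twice gives a map $X_i\to Y_s(V)$. Its composite with $\alpha_i$ is zero on homology, hence null-homotopic by Lemma \ref{lem:rational}. Under \eqref{eq:homotopy}, this says that $w_i$ maps to zero. Therefore so does $a^{e_i}w_i$, and $\theta_s(z_i)=0$.

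\emph{Step 3: each $z_i$ vanishes in $\pi_*L_{K(n)}(E\wedge Z_i)$.}
Assume this for all smaller indices. Then $L_{K(n)}(E\wedge Z_i)$ is the free $K(n)$-local $\cO$-algebra on a finite free $E$-module. Its homotopy is torsion-free by Lemma \ref{lem:free}, so the torsion class $z_i$ maps to zero.

Finally, by Lemma \ref{lem:realize}, the composite $Z_l\to\cZ(\Sigma^\infty_+\Omega^2_{>0}X)\to\Sigma^\infty_+\Sph(X)$ sends $z_l$ to the reduced class of $\sph\circ(a^{e_l}\hat\alpha)$. The proposition follows from Step 3 and \eqref{eq:completion}.
\end{proof}

\begin{remark}
The Hopf map $S^3\to S^2$ illustrates Step 3. It is represented by the loop which exchanges two discs, and this loop becomes $\mathbb{RP}^1$ in $\cO(2)_{h\Sigma_2}=\mathbb{RP}^\infty$. Its class is nonzero in complex bordism, but vanishes in $K(n)$-local $E$-homology.
\end{remark}

\section{Obstruction classes and proof of integral splitting}
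\subsection{Extending a trivialization over a cell}

\begin{proposition}\label{prop:extend}
Let $P$ be a Hamiltonian fibration over a minimal complex, and let $k\geq2$. Every trivialization $t$ of $\cH_{MU}$ over the $(k-1)$-skeleton extends over the $k$-skeleton.
\end{proposition}
\begin{proof}
Fix a $k$-cell, with attaching map $\alpha$ and obstruction $\ob\in MU_{k-1}(F)$. Fix also $p,n,j$, and write $\cE=\cE_{E\wedge MU}=E\wedge MU\wedge F$. By Lemma \ref{lem:detect}, it suffices to show that $\ob$ vanishes in $\pi_*(\cE/I_j)$. Trivializations of $\cH_E$ and of $\cH_{MU}$ both induce trivializations of $\cH_{E\wedge MU}$, and we compare them there.

If $k=2$, the cell is a single sphere. By Proposition \ref{prop:trivial}, $\cH_E$ is trivial on it, so $\ob$ vanishes in $\pi_*\cE$.

Let $k\geq3$. Choose a finite subcomplex $X'$ of the $(k-1)$-skeleton containing the image of $\alpha$, and put $X=X'\cup_\alpha D^k$. If necessary, wedge on a $2$-sphere carrying the trivial fibration, so that $X'$ has a $2$-cell. By Proposition \ref{prop:bound}, the family of spheres $\sph\circ(a^e\hat\alpha)$ in $X'$ extends over a finite connected complex $T'\supset S^{k-3}$ such that the reduced fundamental class satisfies
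\begin{equation}\label{eq:bounds}
[S^{k-3}]=0\quad\text{in }(E/I_j)_{k-3}(T').
\end{equation}
Let $\hat\chi:D^{k-2}\to\Omega^2X$ be adjoint to the characteristic map of the cell. Using $\sph\circ(a^e\hat\chi)$, extend the family to a family of spheres in $X$ over $T=T'\cup D^{k-2}$.

Proposition \ref{prop:trivial} gives a thickening $(U,\Sigma,f)$ and a trivialization $\Psi$ of $f^*\cH_E$. Extend $t$ to a neighborhood of $X'$ in $X$. Choose an open set $U'$, with $T'\subset U'\subset U$, such that $f$ maps $\Sigma'=\pi^{-1}(U')$ into that neighborhood. Set
\[
g=t^{-1}\Psi\in\cE^0(\Sigma').
\]
The proper holomorphic map $\pi:\Sigma'\to U'$ has a Gysin map for the $E$-module $\cE$. Thus $\pi_!g$ defines a map of $E$-modules $E\wedge U'_+\to\Sigma^{-2}\cE$. Along $S^{k-3}$ the map $\pi$ is a submersion and the family of curves is a product, so base change gives
\begin{equation}\label{eq:pairing}
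\langle\pi_!g,[S^{k-3}]\rangle=\langle g,[\CP^1]\times[S^{k-3}]\rangle\in\pi_{k-1}\cE .
\end{equation}
By \eqref{eq:bounds}, this element vanishes in $\pi_*(\cE/I_j)$.

We now compute the right side of \eqref{eq:pairing}. Over $D^{k-2}$, the map $f$ factors as
\[
\CP^1\times D^{k-2}\to S^2\vee D^k\to X,
\]
where $S^2$ maps into $X'$ by $a^e$. The induced map $\CP^1\times(D^{k-2},S^{k-3})\to(D^k,S^{k-1})$ has degree $\pm1$. Extend $t_D$ over $S^2\vee D^k$ by using $t$ on $S^2$, and let $h=t_D^{-1}\Psi$. This is a unit of $\cE^0(\CP^1\times D^{k-2})$.By \eqref{eq:obstruction}, on $\CP^1\times S^{k-3}$ we have $g=h+\ob\cdot\iota\cdot h$. The first term extends over the disc, so it pairs to zero with $[\CP^1]\times[S^{k-3}]$. The second is pulled back from the top cell, and pairs to $\pm\ob\cdot h_0$, where $h_0\in\pi_0\cE$ is the value of $h$ at a point. Right multiplication by the unit $h_0$ is an automorphism of the $E$-module $\cE$. Hence $\ob$ vanishes in $\pi_*(\cE/I_j)$.
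\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:proj}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\Ham(M,\omega)$ is connected, so $P$ is pulled back from the quotient $B'$ of $B$ by its $1$-skeleton. This quotient is simply connected. Its homology agrees with that of $B$ in degrees $\geq3$, and differs from it by a free summand in degree $2$. Thus $H_*(B';\Lambda)$ is free.

We construct a minimal complex $X$ and a $\Lambda$-homology isomorphism $X\to B'$, one skeleton at a time. Suppose that $X^{(k-1)}\to B'$ is an isomorphism on $\Lambda$-homology in degrees below $k$. The localized relative Hurewicz theorem gives
\[
\pi_k(B',X^{(k-1)})\otimes\Lambda\cong H_k(B',X^{(k-1)};\Lambda)\cong H_k(B';\Lambda).
\]
Attach $k$-cells along elements of $\pi_k(B',X^{(k-1)})$ which give a basis. Their cellular boundaries vanish, because $H_{k-1}(X^{(k-1)};\Z)$ injects into $H_{k-1}(B';\Lambda)$.

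By Proposition \ref{prop:extend} and induction over skeleta, $\cH_{MU}$ is trivial on $X$. On $B'$, the local system $\cH_{MU_\Lambda}$ is classified by a map to the universal cover of $BGL_1(\cE_{MU_\Lambda})$, which is a $\Lambda$-local space. This map is null-homotopic on $X$, and hence on $B'$.

Pulling back to $B$ and dualizing, we obtain a fiberwise equivalence $MU_\Lambda\wedge P_{x+}\simeq MU_\Lambda\wedge M_+$, which we normalize to be the identity at the base point. It defines the required extension $\Sigma^\infty_+P\to MU_\Lambda\wedge M_+$.

Combining this extension with the projection to $B$ gives a map $\Sigma^\infty_+P\to MU_\Lambda\wedge(B\times M)_+$. Together with the action $MU_\Lambda\wedge\mathbb E\to\mathbb E$, it induces a map $\mathbb E^*(B\times M)\to\mathbb E^*(P)$. This map is natural for subcomplexes of $B$ and is an isomorphism over each cell. It is therefore an isomorphism, compatible with restriction to the fiber.
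\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
A relatively ample line bundle gives a closed $2$-form on $P$ which is K\"ahler on the fibers. As $B$ is simply connected, $P\to B$ is then a Hamiltonian fibration \cite[Theorem 1.1]{LM}. Also, $B$ has the homotopy type of a finite complex. Apply Theorem \ref{thm:main} with $\Lambda=\Z_{(p)}$ or $\Lambda=\Z$. The isomorphism constructed in its proof respects the filtrations by skeleta of $B$. It thus identifies the spectral sequence of $P$ with that of $B\times M$, which degenerates.
\end{proof}

\end{document}
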